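\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\m}{\mathfrak m}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Cl}{\operatorname{Cl}}
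\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\res}{\operatorname{res}}

\begin{document}
\title[Rationality of terminal threefolds]{Rationality of rationally connected terminal threefolds with a ramified endomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a rationally connected projective threefold with terminal singularities is rational if it has an endomorphism ramified in codimension one. In particular, smooth rationally connected threefolds and terminal Fano threefolds are rational if they have a surjective endomorphism of degree $>1$. Examples which are not stably rational show that the ramification hypothesis cannot be dropped and that canonical singularities cannot be allowed.
\end{abstract}
\maketitle

\section{Introduction}
Varieties are defined over $\C$, and $R_f$ denotes the ramification divisor of a finite morphism $f$. Our results are Theorems \ref{main}, \ref{sharp} and \ref{mmp}.

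\begin{theorem}\label{main}
Let $X$ be a rationally connected projective threefold with terminal singularities. If $X$ has a surjective endomorphism $f$ with $R_f\ne0$, then $X$ is rational.
\end{theorem}

\begin{corollary}\label{cor}
Let $X$ be a rationally connected projective threefold with terminal singularities and a surjective endomorphism $f$ of degree $>1$. Then $X$ is rational in each of the following cases.
\begin{itemize}
\item[(1)] $X$ is Gorenstein, for instance smooth.
\item[(2)] $K_X^3\ne0$ or $-K_X$ is big, for instance $X$ is Fano.
\item[(3)] $f$ is polarized.
\end{itemize}
\end{corollary}

Zhang \cite[Theorem 1.1]{Z2} proved Theorem \ref{main} when $X$ is $\Q$-factorial and has a $K_X$-negative extremal contraction onto a curve or a surface. We use his theorem. It leaves open the threefolds without such a contraction, notably the singular Fano threefolds of Picard number one. He noted that some of the examples of Koll\'ar and Xu \cite{KX} might be irrational. By Corollary \ref{cor}(2), the terminal ones of dimension three are rational.

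One would like to assume only $\deg f>1$ in Theorem \ref{main}. This is impossible, even in the setting of \cite[Theorem 1.1]{Z2}.

\begin{theorem}\label{sharp}
There are rationally connected $\Q$-factorial projective threefolds $X_1$ and $X_2$, neither of them stably rational, such that:
\begin{itemize}
\item[(1)] $X_1$ is terminal, has a $K_{X_1}$-negative extremal contraction onto a surface, and has an endomorphism of degree $9$.
\item[(2)] $X_2$ is canonical and has a polarized endomorphism $f$ with $R_f\neq0$.
\end{itemize}
\end{theorem}

The proof of Theorem \ref{main} starts with an equivariant minimal model program (MMP). Such programs were constructed in \cite[Theorem 1.3]{Z2} when $-K_X$ is big, and in \cite{MZ} when $X$ is smooth and $f$ is $\delta$-primitive.

\begin{theorem}\label{mmp}
Let $f$ be a surjective endomorphism of degree $>1$ of a $\Q$-factorial terminal projective threefold $X$.
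\begin{itemize}
\item[(1)] Every $K_X$-negative flipping ray is periodic under $f_*$.
\item[(2)] If $X$ is rationally connected and $R_f\ne0$, then some MMP of $X$, ending with a Mori fibre space, is equivariant for an iterate of $f$.
\end{itemize}
\end{theorem}

This reduces Theorem \ref{main} to Fano threefolds of Picard number one. For these we prove a dichotomy. Either an iterate of $f$ has a totally invariant divisorial valuation, or $X$ is an orbifold whose tangent bundle is nef on every map from $\PP^1$. In the first case rationality comes from a vector field or a two-ray game. In the second case we determine the universal cover of the orbifold by deforming rational curves.

\begin{remark}
Finer structure theorems are known for some smooth varieties. A smooth Fano threefold with a non-isomorphic surjective endomorphism is toric or the product of $\PP^1$ and a del Pezzo surface \cite{MZZ}. A smooth rationally connected threefold of Picard number two with an int-amplified endomorphism is toric \cite{CMZ}. Galois endomorphisms are treated in \cite{JL}, and pseudo-effectivity of the tangent sheaf in \cite{MaZ}.

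Our use of the trace on differential forms follows Kawakami and Totaro \cite{KT}. Section \ref{sconvex} adapts the orbifold version of Mori's argument, given by Li and Zhou \cite{LZ} for ample tangent bundles. The obstruction in Theorem \ref{sharp} is that of Artin and Mumford \cite{AM}.
\end{remark}

\section{Preliminary results}

\begin{setup}\label{conv}
{\bf Conventions.} We use the language of \cite{KM}.

(1) Endomorphisms are surjective, hence finite. A closed set $Z$ is \emph{totally invariant} if $f^{-1}(Z)=Z$, and \emph{totally periodic} if this holds for an iterate. If $f^{-1}(Z)\subseteq Z$, all components of $Z$ are totally periodic.

(2) For a finite morphism $F$ of normal varieties or germs, the trace divided by the degree splits $\OO\to F_*\OO$ and $\Omega^{[1]}\to F_*\Omega^{[1]}$. If $C=F^{-1}(C')$ is an irreducible curve, it induces the normalized trace of $C\to C'$.

(3) The map $f_*$ permutes the extremal rays of the Mori cone, and the locus of a ray is the inverse image of the locus of its image. If a ray is fixed, $f$ descends along its contraction or flip. See \cite[Lemmas 2.11, 2.12, 3.6]{Z1}.

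(4) The \emph{chart} at a point of a terminal threefold is the germ of its index-one cover. It is smooth or an isolated hypersurface singularity, so its link is simply connected. Hence finite morphisms lift to charts. If all charts of $X$ are smooth, they define an orbifold $\cX$. An orbifold is \emph{convex} if its tangent bundle has nef pullback under every map from $\PP^1$.

(5) A rationally connected threefold birational to $\PP^1\times S$ is rational. This applies if $\Gm$ acts on it nontrivially.
\end{setup}

\begin{lemma}\label{small}
\begin{itemize}
\item[(1)] Let $F$ be a finite endomorphism of a terminal threefold $Y$, projective or a germ. After iteration, $F$ lifts to every small $\Q$-factorialization. If $Y$ is a germ and is not $\Q$-factorial, then after iteration $F^*D\sim_\Q eD$ for some $e>0$ and some divisor $D$ which is not $\Q$-Cartier.
\item[(2)] Let $F$ be a finite endomorphism of degree $q^3$ of a normal threefold germ $(Y,y)$. Let $D$ be $\Q$-Cartier exactly off $y$, with $F^*D\sim_\Q eD$ and $e>0$. Suppose that the divisorial algebras of $\pm D$ are finitely generated, and let $Y^\pm\to Y$ be the associated small modifications. Then $F$ lifts to finite endomorphisms of $Y^\pm$ and of the normalized graph $\widehat Y$ of $Y^-\dashrightarrow Y^+$. After iteration, $F^*E=qE$ for every exceptional prime divisor $E\subset\widehat Y$.
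\end{itemize}
\end{lemma}

\begin{proof}
The normalized pullback of the small model of $D$ is the small model of $F^*D$.

(1) The relative nef cones of the finitely many small $\Q$-factorializations are rational polyhedral and cover $(\Cl Y/\Pic Y)_\R$. The automorphism $F^*$ of this space maps each of them into another. So it permutes them, and it permutes their edges.

(2) The lifts exist by the first remark. The pullbacks to $\widehat Y$ of the two strict transforms of $D$ differ by a relatively ample exceptional $\Q$-divisor $B$, and $F^*B=eB$. Since $B^3\neq0$, we get $e=q$.
\end{proof}

The next inequality is used both for flips and for Fano threefolds.

\begin{lemma}\label{slope}
Let $g$ be an endomorphism of a terminal projective threefold $X$, and $H$ an ample Cartier divisor with $T_X(H)$ globally generated. Let $\cX$ be either the smooth locus of $X$ or, if it exists, the orbifold of $X$. Let $\nu:\PP^1\to\cX$ have as image a curve $C\subset X$. Let $y$ and $c=g(y)\in C$ be smooth points of $X$, and let $e$ be the local degree of $g$ at $y$. Put
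$$\epsilon=\deg(\PP^1/C)\cdot\max_{C'\subset g^{-1}(C)}\frac{H\cdot C'}{\deg(C'/C)}.$$
Then every line subbundle of $\nu^*\Omega^1_{\cX}$ has degree at most $e\,\epsilon$.
\end{lemma}

\begin{proof}
Let $L\subset\nu^*\Omega^1_\cX$ have maximal degree $b$; we may assume $b>0$. Let $\cA$ be the normalization of $\OO_\cX$ in the source of $g$, and $\cA(N)$ its twist by the divisor $NH$ on the source. These sheaves are Cohen--Macaulay, hence locally free. A section $u$ of $T_X(H)$ defines
\begin{equation}\label{alpha}
\Omega^1_\cX\to\cA(1),\qquad dw\mapsto u(g^*w).
\end{equation}

Choose a local coordinate $w$ at $c$ such that $dw$ spans $L$ at a point over $c$. Let $v$ be a valuation centred at $y$ with $v\circ g^*=\operatorname{ord}_c$. Since $\m_y^e\subset g^*\m_c$, we have $v(\m_y)\ge1/e$. A function in $\m_y$ is integral over the product of $\m_y$ and its Jacobian ideal. Hence we can choose $u$ with $v(u(g^*w))\le1-1/e$.

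Complete $\PP^1\times\cX$ along the graph of $\nu$, with ideal $\m$, so that $\m/\m^2=\nu^*\Omega^1_\cX$. By \eqref{alpha}, a local generator of $L$ gives a section of $\cA(1)/\m\cA(1)$. Lift it to $\alpha$, and let $s_N$ be the $\m$-adic order of $\alpha^N$. The estimate for $v$ gives $s_N\le(1-1/e)N$. So for infinitely many $N$ we have $s_N-N<s_i-i$ for all $0\le i<N$. For these $N$, the binomial formula shows that the leading form of $\alpha^N$ is independent of the lift. It defines a nonzero map
$$L^N\to\Sym^{s_N}(\nu^*\Omega^1_\cX)\otimes\nu^*\cA(N).$$
Filter $\nu^*\cA$ by torsion-free rank one sheaves on the reduced components of its spectrum. This shows that the slopes of $\nu^*\cA(N)$ are at most $N\epsilon+O(1)$. Thus $Nb\le(1-1/e)Nb+N\epsilon+O(1)$, and we let $N\to\infty$.
\end{proof}

\begin{lemma}\label{conic}
Let $V\to Z^0$ be a smooth $\PP^1$-fibration over a smooth quasi-projective rational surface. Suppose that $Z^0$ is dominated by a family of nonconstant maps from $\PP^1$ minus three points. Then $V$ is rational.
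\end{lemma}

\begin{proof}
By \cite{Sa}, $V$ is birational to a standard conic bundle over a smooth projective surface $Z$ dominating a compactification of $Z^0$. Its discriminant $B$ is the ramification locus of the Brauer class, so it lies over the boundary. If $B=0$, the class is trivial and we are done. Otherwise we use Iskovskikh's criterion \cite[Theorem 2.3(3)]{Z2}: it suffices to find a $\PP^1$-fibration on $Z$, or on a blowup, whose fibres have degree $\le3$ on the discriminant.

A general curve $\ell$ of the family has $(K_Z+B)\cdot\ell\le1$ and $K_Z\cdot\ell\le-2$. So $2K_Z+B$ is not pseudo-effective. Run the $(K_Z+\frac12B)$-MMP. The divisor $K_Z+B$ is nonnegative on the components of $B$ \cite[Lemma 2.5]{Z2}. Hence each step contracts a $(-1)$-curve which is either $(K_Z+B)$-trivial or disjoint from $B$, and this nonnegativity persists.

We reach either a ruling of the required kind, or $\PP^2$ with $B$ of degree $\le5$. Degree $5$ would give $(K_Z+B)\cdot\ell\ge2$. In degree $\le4$, we project from a general point of the image of $B$.
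\end{proof}

\section{Periodic extremal rays}

In this section $X$ is a $\Q$-factorial terminal projective threefold, $H$ is as in Lemma \ref{slope}, and $f$ has degree $d>1$.

\begin{lemma}\label{flip}
Every $K_X$-negative flipping ray is periodic.
\end{lemma}

\begin{proof}
Suppose not. The loci of the successive images of the ray have a nonincreasing number of components. So for a suitable forward image $C_0$ of a flipping curve, the rational curves $C_n=f^n(C_0)$ are distinct, do not move, and satisfy $f^{-1}(C_{n+1})=C_n$.

\emph{Case} (1). The set of $n$ with $C_n\subset R_f$ has density zero. Then the multiplicity $e_n$ of $f^n$ along $C_0$ grows subexponentially, and $\deg(C_0/C_n)=d^n/e_n$. If $n\gg0$ and $C_n$ lay in the smooth locus, it would be free by Lemma \ref{slope}. So $C_n$ contains a singular point of $X$ for all large $n$.

Hence there are a point $x$ and $j>0$ with $x\in C_n\cap C_{n+j}$ for infinitely many $n$. The corresponding sets $f^{-n}(x)$ lie in the finite set $C_0\cap C_j$, so two of them coincide. After iteration and renumbering, $f^{-1}(x)=x$ and $x\in C_n$ for all $n$.

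Fix a parameter ideal $\mathfrak q\subset\OO_{X,x}$ of colength $l$, and put $Z_n=C_n\cup\dots\cup C_{n+l}$. Let $\delta_n$ be the colength of $\OO_{Z_n,x}$ in its normalization. By \ref{conv}(2), $\delta_{n+1}\le\delta_n$. Given $N$, choose $n$ so that $f^N$ has degree $d^N$ on every component of $Z_n$. The ideal $f^{N*}\mathfrak q$ has colength $ld^N$. On the normalization of $Z_n$ it generates an ideal of colength at least $(l+1)d^N$. So $ld^N\ge(l+1)d^N-\delta_0$, which fails for large $N$.

\emph{Case} (2). That set has positive upper density. Then, for some $j>0$, a prime divisor contains both $C_n$ and $C_{n+j}$ for infinitely many $n$. It is therefore totally periodic. Passing to an inverse image and iterating, we get a totally invariant prime divisor $\Sigma$ containing a curve $C$ of the original ray. Put $h=f|_\Sigma$.

If $\deg h>1$, we argue as in \cite[Theorem 2.16]{Z2}. On the normalization of $\Sigma$, the curve $h^n(C)$ is the pullback of $h^{n+1}(C)$ for large $n$. The Mumford intersection numbers of these curves have bounded denominators and are divisible by all powers of $\deg h$, so they vanish. By the Hodge index theorem the curves are proportional, a contradiction.

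If $\deg h=1$, then $h$ is an automorphism and $f^*\Sigma=d\Sigma$. So $\Sigma|_\Sigma\equiv0$, and $C$ is not in the singular locus of $\Sigma$. The maps $h^{-n}\circ f^n:d^n\Sigma\to\Sigma$ are compatible, and they retract the formal completion along $\Sigma$ onto $\Sigma$. The inverse image of $C$ contains a formal surface meeting $\Sigma$ exactly in $C$. On its normalization $C^2=0$, because $\Sigma\cdot C=0$. So $\OO(-H)$ has no nonzero section there. But over an affine open set of the flipping contraction, the sections of $\OO(-H)$ have no common zero off the flipping locus. This is a contradiction.
\end{proof}

\begin{lemma}\label{ray}
If $X$ is rationally connected and $R_f\ne0$, some $K_X$-negative extremal ray is periodic or of fibre type.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{flip}, all such rays are divisorial. Let $\sigma$ be the contraction of one, with exceptional divisor $E$, and put $E_n=f^n(E)$. The curves in $E$ span a subspace of $N_1(X)$ of dimension $\le2$. So the ray would be periodic if $E$ were. Hence the $E_n$ are distinct, and $f^*E_{n+1}=E_n$ for large $n$. Let $\mathcal E$ be the set of all $E_n$, for all these rays.

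Let $U\subset N^1(X)$ be the largest $f^*$-stable rational subspace on which all eigenvalues are algebraic units. It is spanned by the classes which, for every $n$, are pullbacks of Weil divisors by $f^n$. Thus $\mathcal E\subset U$. Triple products of such classes have bounded denominators and are divisible by every $d^n$, so $U^3=0$.

In particular $E^3=0$, so $\sigma(E)$ is a curve. Let $\ell$ be a general fibre over it; then $E\cdot\ell=K_X\cdot\ell=-1$. For $D\in U$, write $D+(D\cdot\ell)E=\sigma^*D'$. Multiplying by $E^2$ gives $D'\cdot\sigma(E)=0$. Applying this to $f^{n*}D$, and writing $\ell_n=f^n(\ell)$, we get
\begin{equation}\label{restr}
D|_{E_n}\equiv-c\,E_n|_{E_n},\quad\text{where $c$ has the sign of $D\cdot\ell_n$.}
\end{equation}
Put $\langle D,D'\rangle=D\cdot D'\cdot H$. Since $-E|_E$ has square zero and is positive on $\ell$, every member of $\mathcal E$ has negative square for this form.

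\begin{claim}
There is a nef Cartier divisor $D\in U$ with $\langle D,D\rangle>0$ which is positive on every $K_X$-negative extremal ray.
\end{claim}

First, every infinite subset of $\mathcal E$ supports an effective divisor of positive square. Indeed, it supports nonzero effective divisors $D_1\sim_\Q D_2$ without common components. If they meet, $D_1$ works. Otherwise they define a fibration over a curve. Only finitely many vertical prime divisors have negative square, so we can add to $D_1$ a small multiple of a horizontal member.

So each orbit contains a divisor $E'$ meeting two other members $E''$ and $E'''$. Suppose that a curve $\Gamma\subset E'$ has $E'\cdot\Gamma>0$. By \eqref{restr}, both $E''$ and $E'''$ are negative on $\Gamma$, so both contain it. This contradicts \eqref{restr} on $E''$. Hence $-E'|_{E'}$ is nef, and so is $-E_n|_{E_n}$ for every member of the orbit.

Zariski decomposition on a general hyperplane section now gives an effective $D$, supported on $\mathcal E$, with positive square and nonnegative pairing with each of its components. It is nef by \eqref{restr}. Only finitely many prime divisors are orthogonal to $D$. So a multiple of $\sum_{j\le J}f^{j*}D$, with $J$ large, proves the claim.

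By the cone theorem $M=K_X+7D$ is nef. We use the Hodge index theorem in the following form: if a subspace $V$ has $V^3=0$ and $P\in V$ is nef with $P^2\not\equiv0$, then $P\cdot V=\R P^2$. Thus the squares of all such $P$ are proportional. In particular $\gamma=D^2$ is an eigenvector of $f^*$. Its eigenvalue is a positive rational unit, so $f^*\gamma=\gamma$ and $f_*\gamma=d\gamma$. Now
$$0\le R_f\cdot\gamma=(1-d)K_X\cdot\gamma=(1-d)M\cdot\gamma\le0.$$

Let $V$ be spanned by all $f^{j*}M$ and $f^{j*}D$. Sums of these nef classes vanish on $\gamma$, so they are not big. Hence $V^3=0$ and $V\cdot V=\R\gamma$. So $f^*$ preserves the nondegenerate form $\langle\ ,\,\rangle$ on the rational subspace $V$. Its determinant there is $\pm1$, whence $V\subset U$ and $R_f=K_X-f^*K_X\in U$.

For large $n$ the map $\ell_n\to\ell_{n+1}$ is birational, because the nonzero numbers $E_n\cdot\ell_n$ have bounded denominators. So $K_X\cdot\ell_n-K_X\cdot\ell_{n+1}=R_f\cdot\ell_n\ge0$. Also $K_X\cdot\ell_n$ is either nonnegative or $-1$. Hence $R_f\cdot\ell_n=0$ for $n\ge n_0$, and $R_f\cap E_n=\emptyset$ by \eqref{restr}.

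The $E_n$ with $n\ge n_0$ support a divisor of positive square, and they are disjoint from every $f^{-j}(R_f)$. So these inverse images have finitely many components in all, and the components of $R_f$ are totally periodic. Each is then an eigenvector of an iterate of $f^*$ with an integer eigenvalue $>1$. This contradicts $0\ne R_f\in U$.
\end{proof}

\section{Invariant divisors over $\Q$-Fano threefolds}

\begin{setup}\label{fano}
In this section and the next, $X$ is a $\Q$-factorial terminal Fano threefold of Picard number one, and $f$ has degree $q^3>1$. Thus $f^*D\sim_\Q qD$ for every divisor $D$.

A prime divisor $E$ over $X$ is \emph{invariant} if $v=\operatorname{ord}_E$ satisfies $v\circ f^*=qv$ and is the only extension of its restriction to $f^*\C(X)$. We call $f$ \emph{special} if, after iteration, there is an invariant divisor $E$ of one of the following types.
\begin{itemize}
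\item[(a)] $E$ lies on $X$.
\item[(b)] The centre of $E$ is a curve.
\item[(c)] $E$ comes from the blowup of a chart which is a node.
\end{itemize}
\end{setup}

\begin{lemma}\label{node}
If the chart at $x\in X$ is singular, then it is a node, $x$ is totally periodic, an iterate of $f$ lifts to the small resolutions of the chart, and $f$ is special.
\end{lemma}

\begin{proof}
On a singular chart $(Y,y)$, the conormal sequence shows that $H^2_y(\Omega^{[1]})$ is dual to the Tjurina algebra $\OO/\tau$. On a smooth chart this group vanishes. Pullback is injective on it by \ref{conv}(2). So the finite set of points with singular chart contains its inverse image. After iteration, $f$ lifts to an endomorphism $F$ of $(Y,y)$ of degree $q^3$.

Let $(\OO,\m)$ be the complete local ring. The Fitting decompositions of $F^*$ on the rings $\OO/\m^N$ give $\OO=A\oplus P$. Here $A$ is a subring on which $F^*$ is bijective, and $P\neq0$ is the ideal of those $\phi$ with $F^{n*}\phi\to0$. Injectivity on $H^2_y(\Omega^{[1]})$ gives $P\subset\tau$.

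Suppose that $Y$ is not $\Q$-factorial. Then Lemma \ref{small} applies, and $F^*E=qE$ gives $P=\m$. So $\tau=\m$, the chart is a node, and $\widehat Y$ is its blowup. All assertions follow.

Suppose that $Y$ is $\Q$-factorial. Choose four generators of $\m$, namely $x_i\in P$ and $t_j\in A$. A relation among the $t_j$ would make the equation of $Y$ independent of the $x_i$, which is impossible for an isolated singularity. So $A=\C[[t_j]]$, of dimension $\le2$. If $\dim A=2$, then $P$ defines a smooth divisor through $y$. It is not Cartier, and $\Cl Y$ is torsion free, a contradiction. If $\dim A=0$, then $Y$ is a node, again a contradiction.

So $A=\C[[t]]$. Since $x_1,x_2,x_3\in\tau\ne\m$, the quadratic part of the equation is a nondegenerate form in the $x_i$. Thus $Y$ has the form $Q(x')=t^k$, and $Y_0=\{t=0\}$ is an $A_1$-point. The trace splits pullback on $\mathcal R=(\Omega^1/\OO\,dt)^{**}$. Hence $F^*$ is injective on
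$$H^1_y(\mathcal R/t\mathcal R)=\Omega^{[1]}_{Y_0}/(\mathcal R/t\mathcal R).$$
This module is nonzero, because $\mathcal R\cong T_{Y/A}$ and the Euler field of $Y_0$ does not extend to a vector field killing $t$. But $P$ generates the maximal ideal of $Y_0$. Lifting $F$ to the double cover $\C^2$ of $Y_0$, we see that $F^*$ is nilpotent on this module. This is a contradiction.
\end{proof}

\begin{lemma}\label{convex}
If $f$ is not special, then the orbifold $\cX$ exists and is convex.
\end{lemma}

\begin{proof}
It exists by Lemma \ref{node}. Suppose that $\nu^*T_\cX$ is not nef for some $\nu:\PP^1\to\cX$, with image $C$. Take $H$ as in Lemma \ref{slope}, with $f^*H\sim qH$. For $g=f^n$ we have $\epsilon=q^{-n}\deg\nu^*H$.

\emph{Step} 1. $C$ is totally periodic. Let $\kappa_n(x)$ be the largest local degree of $f^n$ on $f^{-n}(x)$, and fix $1<\delta<q$. By \cite[Theorem 1.2]{Di}, $\lim\kappa_n^{1/n}$ exists, and it is $\ge\delta$ exactly on a proper closed set $\Sigma$. The points all of whose iterated preimages lie in $\Sigma$ form a totally invariant closed set. If $C$ were not in this set, a very general point of $C$ would have $f^n$-preimages of local degree $O(\delta^n)$. Then $\nu^*T_\cX$ would be nef by Lemma \ref{slope}. No surface is totally periodic, so we may assume $f^{-1}(C)=C$.

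\emph{Step} 2. In every chart, the branches of $C$ are smooth. By \ref{conv}(2), if $C$ is smooth in the chart at $x$, then it is normal in the chart at $f(x)$. So the remaining points are totally periodic, and after iteration each branch $B$ at such a point is totally invariant. The lift $F$ of $f$ has degree $q$ on $B$. If $\phi$ is in the normalization of $\OO_B$, then $F^{n*}\phi\in\OO_B$ for large $n$. Taking the trace gives $\phi\in\OO_B$.

Separating the branches, we get a germ of orbifold along a smooth orbifold curve $\cC$, \'etale over $\cX$. It has an endomorphism $F$ of degree $q^3$ with $F^{-1}(\cC)=\cC$. Let $I$ be the ideal of $\cC$, and measure degrees after pullback to $\PP^1$. As $\Omega^1_\cC$ has negative degree, $I/I^2$ has slopes $b\ge a$ with $b>0$.

\emph{Step} 3. The curve is not analytically contractible in this germ. Otherwise its contraction is a terminal flipping contraction, to which $F$ descends. The flip exists by \cite{Mo2}. Lemma \ref{small}(2), with $D$ the canonical divisor, then gives an invariant divisor of type (b).

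By Grauert's criterion \cite{Gr} we conclude that $a\le0$. So there is an exact sequence of bundles $0\to L\to I/I^2\to M\to0$ with $\deg L=b$ and $\deg M=a$.

\emph{Step} 4. Suppose that $I$ has local generators $z,w$, with $w$ spanning $L$, such that the $w$'s agree up to units modulo $I^k$. This holds for $k=2$. Give $z,w$ the weights $1,k$, and let $\cG$ be the associated graded algebra. Locally $\cG=\OO_\cC[z,w]$, with transitions $z\mapsto\lambda z$ and $w\mapsto\mu w+\theta z^k$. If
\begin{equation}\label{ext}
0\to M^k\to\cG_k\to L\to0
\end{equation}
splits, we can correct $w$ by multiples of $z^k$ and pass to $k+1$.

If this continues for ever, $w=0$ is a formal surface. The leading term $w^iz^j$ of $F^*w$, with $i$ minimal, gives a nonzero map $F^*L\to L^i\otimes M^j$. So $qb\le ib+ja$, and $i\ge q$. The surface is then a branch of a component $D$ of $R_f$ with $f^*D\ge qD$. Hence $f^*D=qD$, and $f$ is special.

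So \eqref{ext} does not split for some $k$. By the trace, neither does its pullback to $\PP^1$. Hence both summands of $\nu^*\cG_k$ have degree $\le b-1$. If $a=0$, then $\cG_k$ is ample. Grauert's criterion, applied to the blowup of $(w,z^k)$, then contradicts Step 3. Thus $a\le-1$.

\emph{Step} 5. Fix $0<\eta<1/(6k)$, and fix $n$ with $q^{-n}\deg\nu^*H<\eta$. By \ref{conv}(2), some map \eqref{alpha} for $g=f^n$ restricts to a nonzero map $L\to\cA(1)|_\cC$.

Reduce these data modulo a large prime $p$, keeping all splitting types on $\PP^1$, and raise the map to the $p$-th power. We get a map to $\cA(p)/I^{[p]}\cA(p)$, where $I^{[p]}=(z^p,w^p)$, from a line bundle extending $L^p$. It is nonzero at the generic point, since Frobenius is flat on the smooth locus of $X$.

Write $p=sq^n+t$ with $0\le t<q^n$. Then $\cA(p)=\cA(t)\otimes\OO(sH)$. For some $c$ independent of $p$, each $\cA(t)$ has a map to a sum of copies of $\OO(cH)$ which is split injective at the generic point of $C$. Project to a summand and take the leading form for our weights. On $\PP^1$ we obtain a line bundle $\Lambda$ and a nonzero homogeneous map
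$$\Lambda\to\nu^*\bigl(\cG/(z^p,w^p)\bigr),\qquad\deg\Lambda\ge(b-\eta)p.$$

Let $z^lw^i$, with $l,i<p$, be the monomial in the image with the largest $i$. Its coefficient gives $ib+la\ge(b-\eta)p$. So $l\le\eta p$ and $i\ge(1-\eta)p$. Put $j=\lfloor p/2k\rfloor$. Then $j\le i$ and $l+jk<p$.

The operator $\partial/\partial w:\cG\to\cG\otimes L$ is globally defined and preserves $(z^p,w^p)$. Apply it $i-j$ times. Since $i<p$, we get a nonzero map
$$\Lambda\to\nu^*\bigl(L^{i-j}\otimes M^l\otimes\Sym^j\cG_k\bigr).$$
Hence $(b-\eta)p\le(i-j)b+j(b-1)<pb-j$. So $j<\eta p$, which is false.
\end{proof}

We turn to the special case.

\begin{lemma}\label{field}
Let $(Y,E)$ be a log canonical pair, where $Y$ is a $\Q$-factorial klt projective threefold birational to $X$ and $E$ is a prime divisor. Suppose that $f$ induces an endomorphism of $Y$ with $f^*E=qE$. Let $\pi:Y\to Z$ be either the map from $Y=X$ to a point, or an equivariant fibration over $\PP^1$ of relative Picard number one. If $\pi(E)=Z$ and $-(K_Y+E)$ is $\pi$-ample, then $X$ is rational.
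\end{lemma}

\begin{proof}
We work over the generic point of $Z$ and disregard vertical subvarieties. The effective divisor $R'=R_f-(q-1)E$ is $\pi$-ample and does not contain $E$. Let $\Gamma\subseteq E$ be minimal among the totally periodic subvarieties lying in no $f^{i*}R'$. Iterate so that $\Gamma$ is totally invariant.

Let $\cT$ be the sheaf of vector fields over $Z$ which are tangent to $E$ and vanish on $\Gamma$. With $z$ a local equation of a fixed Cartier multiple $mE$, define
$$\res:\cT\to\OO_\Gamma,\qquad\theta\mapsto(\theta(z)/z)|_\Gamma.$$

We first show that $\res\ne0$. If $\Gamma$ has codimension $c\le2$, then at a general point of $\Gamma$ the pair is the product of $\Gamma$ and a finite linear quotient of $\C^c$ with some coordinate hyperplanes \cite[Theorem 4.15]{KM}. The Euler field of $\C^c$ works.

Otherwise $Y=X$ and $\Gamma$ is a point outside $R'$. Pass to the chart, and to a small resolution if it is a node (Lemma \ref{node}). There the lift $F$ is flat, and $F^*T(-\log E)\cong T(-\log E)$. As $E$ has normal crossings off a finite set, the sheaf $\mathcal Ext^1(T(-\log E),\OO)$ has finite length. Pullback multiplies this length by $q^3$, so $T(-\log E)$ is locally free. On the exceptional curve it equals its own pullback, so it is trivial. Hence it is free on the chart.

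Residues of logarithmic forms are regular on the normalization of $E$, so $dz/z\notin\m\,\Omega^1(\log E)$. Therefore $\theta(z)/z$ is a unit for some logarithmic field $\theta$. If $\theta$ does not vanish at $\Gamma$, the pair is a product with a smooth curve, and we use a transversal Euler field instead. Averaging over the group of the chart gives $\res\neq0$.

Let $\Sigma\subsetneq\Gamma$ be the zero set of the ideal $\res(\cT)$. Define $\mathcal L\theta$ by $\mathcal L\theta(\phi)=\operatorname{Tr}_f(\theta(f^*\phi))$. This operation also makes sense on germs. It preserves $\cT$, and it takes a field of residue $1$ to a field whose residue is a positive integer. Hence $f^{-1}(\Sigma)\subseteq\Sigma$. By minimality, each component of $\Sigma$ lies in $f^{i*}R'$ for an arithmetic progression of $i$.

Since $\Cl Y/\Pic Y$ is finite, we can choose $B=\sum_{n'\le i<n}f^{i*}R'$ to be a sum of arbitrarily many effective Cartier divisors containing $\Sigma$. Then $1$ is a section of $\res(\cT)\otimes\OO(B)$. By Serre vanishing it lifts to a section $\theta$ of $\cT(B)$. Since $B\le R_{f^n}$, the field $\mathcal L^n\theta$ is regular. Its residue is a positive integer.

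Consider the linear algebraic group over $\C(Z)$ of automorphisms of the generic fibre which preserve $E$ and fix $\Gamma$ pointwise. The norm of its action on $\OO(-mE)|_\Gamma$ is a character defined over $\C(Z)$. Its differential is nonzero on $\mathcal L^n\theta$. So the group contains a split $\Gm$, and $X$ is rational by \ref{conv}(5).
\end{proof}

\begin{proposition}\label{special}
If $f$ is special, then $X$ is rational.
\end{proposition}

\begin{proof}
Let $E$ and $v$ be as in \ref{fano}, and let $A$ denote the log discrepancy. We first build a boundary from ramification divisors; compare \cite{Yo}. Put $R_n=R_{f^n}$. For a divisorial valuation $w'$ we have $A(w'\circ f^{n*})=A(w')+w'(R_n)$. In particular $v(R_n)=(q^n-1)A(v)$.

For suitable $m$, the divisor $mq^nR_n$ is cut out by a section $s$ of $f^{n*}B$, with $B$ Cartier. Let $s_i\in H^0(iB)$, $1\le i\le N$, be the coefficients of the characteristic polynomial of $s$. Uniqueness of the extension gives $v(s_i)\ge im\,v(R_n)$. For any $w=w'\circ f^{n*}$, the equation satisfied by $s$ gives
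$$w(s_i)\le i\,w'(s)<imq^nA(w)\quad\text{for some } i.$$
Let $\Delta$ be $1/(mq^nN!)$ times a general member of the linear system spanned by the $s_i^{N!/i}$. Then $(X,\Delta)$ is klt and $\Delta\sim_\Q-(1-q^{-n})K_X$. The log discrepancy of $E$ for this pair is at most $q^{-n}A(v)$.

\emph{Case} (1). $E$ lies on $X$. Letting $n\to\infty$, we see that $(X,E)$ is log canonical. Moreover $-(q-1)(K_X+E)\sim_\Q R_f-(q-1)E\ge0$. If this divisor is nonzero, Lemma \ref{field} applies.

Otherwise $f$ is a polarized endomorphism of the log Calabi--Yau pair $(X,E)$. Such a pair, with $X$ of Fano type and $E$ reduced, is a finite quotient of a toric log Calabi--Yau pair \cite[Theorem 1]{MYY}. So $\C(X)$ is the fixed field of a finite monomial action on $\C(x,y,z)$. Every such field is rational \cite{HKY,Pr}.

\medskip
From now on no prime divisor of $X$ is totally periodic. By \cite[Corollary 1.4.3]{BCHM}, there is a $\Q$-factorial model $X'\to X$ of Fano type which extracts exactly $E$. Invariance of $E$ shows that $f$ lifts to $X'$, and $f^*$ acts as $q$ on $N^1(X')$. Run the $(-E)$-MMP, which is equivariant. It contracts no divisor, since that divisor would be totally invariant on $X$. So it ends with a fibration $\pi:Y\to Z$, where $\dim Z\in\{1,2\}$ and $E$ is $\pi$-ample.

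Flipped curves lie in $E$, so $Y\setminus E$ is an open subset of $X$. Complete the boundaries $\Delta$ to klt Calabi--Yau boundaries and let $n\to\infty$. This shows that $(X',E)$ and $(Y,E)$ are log canonical. As above, $-(K_Y+E)$ is $\Q$-effective, hence $\pi$-nef.

\emph{Case} (2). $\dim Z=1$. By Lemma \ref{field}, we may assume that $K_Y+E$ is $\pi$-trivial. Let $(S,E_S)$ be a general fibre. The surface $S^0=S\setminus E_S$ is smooth, and $f$ gives \'etale covers of degree $q^2$ between such surfaces. So $S^0$ has Euler number zero, and $E_S$ has Euler number $\rho(S)+2$.

By adjunction, the connected curve $E_S$ is a cycle or a chain of rational curves. Monodromy is transitive on its components. So it is either a cycle of length $\rho(S)+2$, or a chain of length two with $\rho(S)=1$.

In the first case $(S,E_S)$ is a toric pair, by the complexity criterion of \cite{BMSZ}. The generic fibre of $Y\setminus E$ is then a torsor under a two-dimensional torus over the $C_1$-field $\C(Z)$. The torsor is trivial and the torus is rational \cite{Vo}.

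In the second case the units of $S^0$ modulo constants form an infinite cyclic group. A generator gives a map $S^0\to\Gm$. It is unique up to automorphisms of the target, so it descends to $\C(Z)$ with a form of $\Gm$ as target. One toric blowup at the double point of $E_S$ turns it into a $\PP^1$-fibration of Picard number two. Over $\Gm$ the total space is smooth and the fibres are irreducible, hence smooth. Lemma \ref{conic} applies.

\emph{Case} (3). $\dim Z=2$. The degree of $E\to Z$ is $1$ or $2$, and we may assume that it is $2$. The general fibre $\Phi$ over any curve in $Z$ is irreducible. Indeed, the finite set of curves where this fails contains its inverse image, and a member would give a totally periodic divisor on $X$.

Suppose that $Y$ is smooth at a point of $\Phi\cap E$. If this is the only point of $\Phi\cap E$, then $Y$ is smooth along $\Phi$. Otherwise $E$ is a local section there. In both cases the scheme-theoretic fibre is a smooth $\PP^1$.

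Let $\Theta\subset E\subset X'$ be the union of the curves which are flipped along the way or contracted by $\pi$. It is totally invariant. By Lemma \ref{conic}, it suffices to sweep out $E$ by rational curves, without base points, whose normalizations meet $\Theta\cup\operatorname{Sing}X'$ in at most three points.

For type (b), take the general fibres $\ell$ of the normalization of $E$ over the centre. Let $\operatorname{Diff}$ be the different, and $\Xi=\max(\operatorname{Diff},\Theta)$. Since $(K_{X'}+E)\cdot\ell<0$, we have $\ell\cong\PP^1$ and $\operatorname{Diff}\cdot\ell<2$. The ramification formula gives $K_E+\Xi\ge f^*(K_E+\Xi)$, so $\Xi\cdot\ell\le2$. Every relevant point has coefficient at least $1/2$ in $\Xi$, and four such points would force $\operatorname{Diff}\cdot\ell=2$.

For type (c), the classification \cite{Mo1} shows that the point is a node or its quotient of type $\frac12(1,1,1,0)$. Take the rulings of the exceptional quadric of the chart. By the same formula they meet the inverse image of $\Theta$ at most twice. They meet the fixed conic of the involution once, and $X'$ has no other singular point on $E$.
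\end{proof}

\section{Convex Fano orbifolds}\label{sconvex}

\begin{proposition}\label{homog}
In the situation of \ref{fano}, if $\cX$ exists and is convex, then $X$ is rational.
\end{proposition}

\begin{proof}
The smooth locus of $X$ has finite fundamental group $G$ \cite{Br}. Let $W\to X=W/G$ be the associated cover. Then $W$ is a terminal Fano threefold whose orbifold $\cW$ is convex and simply connected. The group $G$ acts freely off a finite set, and $N^1(W)^G$ has rank one. The map $f$ lifts to a polarized endomorphism of $W$. So, by \cite{KT},
\begin{equation}\label{bott}
H^i(\cW,\Omega^j\otimes M)=0\quad\text{for $i>0$, $j\geq 0$ and every ample line bundle $M$ on $\cW$.}
\end{equation}

A \emph{teardrop} is a nonconstant representable map from the stack $\PP(1,m)$ with $m>1$. Stacks of twisted stable maps of bounded degree are proper \cite{AV}. A twisted stable map of genus zero with at most one marking contains a teardrop if it has any stacky point. To see this, root the tree at the marking, if there is one, and take the component just beyond a stacky point farthest from the root.

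\emph{Case} (1). There is a teardrop. Take one of least degree, and let $\cM$ be its component in the stack of one-pointed twisted stable maps. By minimality and stability, all members of $\cM$ are teardrops. Let $\cU\to\cM$ be the universal curve and $\cU^0$ the complement of the marking. The marking maps to a singular point $w$.

By convexity, $\cM$ is smooth and so is the evaluation $\cU^0\to\cW$. By bend-and-break, the evaluation is finite over $\cW\setminus w$. It is therefore \'etale, and hence an isomorphism there. Zariski's connectedness theorem gives $\cU^0\cong\cW\setminus w$.

Thus $\cU\to\cW$ contracts a single divisor, the marking, to a $\Q$-factorial point. It follows that the coarse space of $\cM$ has Picard number one. Being rationally connected, it is a log del Pezzo surface. By Kawamata--Viehweg vanishing and duality, $H^1$ of every line bundle on $\cM$ vanishes. So the affine bundle $\cU^0\to\cM$ is a line bundle, and $\Gm$ acts on $W$.

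Every point off the zero section flows to $w$. So the complement of this section is $\C^3/\mu_r$ with a diagonal action, and $W$ is its weighted compactification. Since $\cW$ is simply connected, $W$ is a weighted projective space. It is singular, so the weights are not all equal. Hence a Levi subgroup of $\operatorname{Aut}W$ containing $G$ has a central $\Gm$. This torus acts on $X$, and $X$ is rational.

\emph{Case} (2). There is no teardrop. The smooth locus of a terminal Fano threefold contains a rational curve \cite{JLR}. Take a nonconstant map $\PP^1\to\cW$ of least anticanonical degree $\delta$, and its component $\cM$ in the stack of unpointed maps. All members $C$ have domain $\PP^1$. So the universal curve $p:\cU\to\cM$ is a $\PP^1$-bundle. The evaluation $e:\cU\to\cW$ is smooth and proper of relative dimension $\delta-2$, and $\delta\le4$ by bend-and-break.

The map $e$ is representable. Otherwise, dividing a member by an automorphism killed by $e$ would give a teardrop or a map from $\PP^1$ of smaller degree. The fibres of $e$ are connected, because $\cW$ is simply connected.

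\emph{Suppose $\delta=4$.} The members join two general points. Those through a general point are birational onto their images, since on a terminal threefold the general member of a covering family of rational curves of degree $\le2$ avoids the singular points. By \cite[Theorem 0.2]{CMS}, a normal projective variety with a maximal doubly dominant family of rational curves, unsplit at a general point, is the quotient of projective space by the fundamental group of its smooth locus. So $W=\PP^3$.

An involution of $\PP^3$ fixes a line, so $|G|$ is odd. The action then lifts to a four-dimensional representation, which is reducible. Again $\Gm$ acts on $X$.

\emph{Suppose $\delta=3$.} The relative tangent bundle $T_e$ has degree $-1$ on $C$. So over $C\cong\PP^1$ the smooth family $e$ has a section of negative square, which forces its fibres to be rational.

The members through a general point $w$ sweep out a surface $S_w$, all of whose curves are numerically proportional to $C$. For $g\in G$, the surfaces $S_w$ and $gS_{g^{-1}w}$ share a curve. So the class of $C$ is $G$-invariant, and averaging gives $S_w\cdot C>0$. Hence chains of members join any two points, and $\rho(W)=1$ by \cite[IV.3.13.3]{Ko}.

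Put $h=-e^*K_W$, $b=c_1(T_e)$ and $a=c_1(T_p)=xh+yb$. Then $3x-y=2$, and $b^2=\lambda h^2$ because $b^2$ comes from $W$. The classes $\kappa=h+3b$ and $a^2$ come from the threefold $\cM$. Now $\kappa^4=0$ gives $\lambda=-1/9$, and $a^2\kappa^2=0$ gives $y^2=9x^2$. So $a+b=h/3$. That is, $T_p\otimes T_e=e^*M$ with $3M\equiv-K_W$.

The bundle $\mathfrak g=e_*T_e$ has rank three, and the Lie bracket gives $\wedge^2\mathfrak g\cong\mathfrak g$. The map $T_p\to e^*T_\cW$ induces
$$\psi:\Omega^1_\cW\to e_*T_p^{-1}=\mathfrak g\otimes M^{-1}.$$
A general $C$ has $T_\cW|_C=\OO(2)\oplus\OO(1)\oplus\OO$, and $\ker\psi$ annihilates the first two summands. If $\ker\psi$ were nonzero, it would have rank one and degree zero, hence be trivial. This would give a reflexive one-form on $W$, which is impossible.

So $\det\psi$ is a nonzero section of a numerically trivial bundle, and $\psi$ is an isomorphism. Then $\Omega^2\otimes M\cong\Omega^1$. Since $H^1(\cW,\Omega^1)\neq0$, this contradicts \eqref{bott}.

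\emph{Suppose $\delta=2$.} Then $\cW=\cU$ is a $\PP^1$-bundle over a simply connected orbifold surface $\cM$. Its isotropy groups lie in $SL_2$, by terminality at the two fixed points of each element on the fibre. Lifting curves by sections shows that $\cM$ is convex and has no teardrop. A $G$-translate of a fibre gives a nonconstant map $\PP^1\to\cM$.

We repeat the construction on $\cM$. In degree $3$ we get $\PP^2$ by \cite{CMS}. In degree $2$ we get a $\PP^1$-bundle over a simply connected orbifold curve without teardrops, that is, over $\PP^1$. Convexity then gives $\PP^1\times\PP^1$. In particular $W$ is smooth.

If $\cM=\PP^2$, then $G$ interchanges the two extremal rays of $W$, so it contains an involution. The holomorphic Lefschetz formula gives eight fixed points. The topological one gives at most six, a contradiction.

If $\cM=\PP^1\times\PP^1$, convexity makes the bundle trivial over all rulings, so $W=(\PP^1)^3$. The group $G$ permutes the factors transitively, so it contains an element of order three. This element fixes a curve or has a fixed point of type $\frac13(1,1,1)$. Neither is possible, since $X$ is terminal.
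\end{proof}

\section{Proofs of the theorems and the corollary}

\begin{setup}{\bf Proof of Theorem \ref{mmp}.}\end{setup}
Part (1) is Lemma \ref{flip}. For (2), as long as there is no ray of fibre type, Lemma \ref{ray} gives a periodic birational ray. After iteration, $f$ descends along its contraction or flip. The ramification divisor stays nonzero by \cite[Lemma 2.18]{Z2}, so we can repeat. The terminal threefold MMP terminates.

\begin{setup}{\bf Proof of Theorem \ref{main}.}\end{setup}
By Lemma \ref{small}(1), we may assume that $X$ is $\Q$-factorial. By Theorem \ref{mmp} and its proof, we may assume that $X$ is a Mori fibre space, still with $R_f\ne0$. If the base has positive dimension, \cite[Theorem 1.1]{Z2} applies. Otherwise we are in the situation of \ref{fano}. If $f$ is special, we use Proposition \ref{special}. If not, we use Lemma \ref{convex} and Proposition \ref{homog}.

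\begin{setup}{\bf Proof of Corollary \ref{cor}.}\end{setup}
Suppose that $R_f=0$, so that $K_X=f^*K_X$. In case (1), $f$ is \'etale by \ref{conv}(4), whereas $X$ is simply connected. In case (2), pullback multiplies $K_X^3$ and the volume of $-K_X$ by $\deg f$. In case (3), $f^*$ has no eigenvalue $1$ on $N^1(X)$, so $K_X\equiv0$. This is impossible for a uniruled terminal variety. Thus $R_f\neq0$ in every case.

\begin{setup}{\bf Proof of Theorem \ref{sharp}.}\end{setup}
(1) Let $S\to\PP^1$ be the smooth conic bundle surface
$$xy=(u^4-1)z^2,$$
completed at $u=\infty$ using the coordinates $x/u^2$, $y/u^2$, $z$. Let $A$ be an elliptic curve and $a_0\in A$ a point of order two. The group $G=\langle\sigma,\tau\rangle\cong(\Z/2)^2$ acts on $A\times S$ by
\begin{align*}
\sigma(a,u,[x:y:z])&=(-a,\,-u,\,[-x:-y:z]),\\
\tau(a,u,[x:y:z])&=(a+a_0,\,u,\,[y:x:z]).
\end{align*}
The element $\tau$ acts freely, while $\sigma$ and $\sigma\tau$ have sixteen fixed points each. So $X_1=(A\times S)/G$ has only points of type $\frac12(1,1,1)$, and is $\Q$-factorial and terminal. It is fibred in rational surfaces over $A/G=\PP^1$, hence rationally connected. The map $[3]\times\mathrm{id}$ commutes with $G$, and descends to an endomorphism of degree $9$.

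The element $\tau$ interchanges the components of every singular fibre of $S$. So $X_1\to Y=(A\times\PP^1)/G$ is a conic bundle of relative Picard number one.

Over the smooth locus of $Y$, the discriminant consists of the images of $A\times\{1\}$ and $A\times\{\sqrt{-1}\}$. These are disjoint elliptic curves avoiding the singular points. Over each, the components of the fibres form the connected double cover $A\to A/\langle a_0\rangle$. On the minimal resolution of $Y$, the Brauer class cannot ramify along the exceptional curves, since these are smooth rational curves meeting no other ramification curve.

So $X_1$ is birational to a standard conic bundle over a smooth rational surface, with smooth disconnected discriminant. By \cite{AM}, its total space has nonzero torsion in $H^3(-,\Z)$, and is not stably rational.

(2) Let $A'$ be the elliptic curve $s^2=u^4-1$, with origin at a zero of $s$. Let $\xi$ be a coordinate on $\PP^1$. The formulas $x/z=s\xi$ and $y/z=s/\xi$ identify $S$ birationally with the quotient of $A'\times\PP^1$ by
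$$\mu(u,s,\xi)=(u,-s,-\xi).$$
Lift $\sigma$ and $\tau$ to $(u,s,\xi)\mapsto(-u,s,-\xi)$ and $(u,s,\xi)\mapsto(u,s,1/\xi)$. Let $\mu$ act trivially on $A$. Then
$$X_2=(A\times A'\times\PP^1)/\langle\sigma,\tau,\mu\rangle$$
is birational to $X_1$.

The only nontrivial elements with fixed points are $\mu$, $\sigma$ and $\sigma\tau$. Each has the eigenvalue $-1$ at least twice. So the quotient map is \'etale in codimension one, and $X_2$ is canonical by the Reid--Tai criterion. The group acts on both elliptic curves by signs and translations of order two. It therefore commutes with the polarized endomorphism $[3]\times[3]\times(\xi\mapsto\xi^9)$. This descends to a polarized endomorphism of $X_2$, ramified along the image of $\xi=0$.

\begin{thebibliography}{BCHM}
\bibitem[AV]{AV} D. Abramovich and A. Vistoli, Compactifying the space of stable maps, J. Amer. Math. Soc. 15 (2002).
\bibitem[AM]{AM} M. Artin and D. Mumford, Some elementary examples of unirational varieties which are not rational, Proc. London Math. Soc. 25 (1972).
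\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem[Br]{Br} L. Braun, The local fundamental group of a Kawamata log terminal singularity is finite, Invent. Math. 226 (2021).
\bibitem[BMSZ]{BMSZ} M. Brown, J. McKernan, R. Svaldi and H. Zong, A geometric characterization of toric varieties, Duke Math. J. 167 (2018).
\bibitem[CMZ]{CMZ} Z. Chen, S. Meng and G. Zhong, On smooth rationally connected projective threefolds of Picard number two admitting int-amplified endomorphisms, arXiv:2506.14274.
\bibitem[CMS]{CMS} K. Cho, Y. Miyaoka and N. I. Shepherd-Barron, Characterizations of projective space and applications to complex symplectic manifolds, Adv. Stud. Pure Math. 35 (2002).
\bibitem[Di]{Di} T.-C. Dinh, Analytic multiplicative cocycles and holomorphic dynamical systems, Complex Var. Elliptic Equ. 54 (2009).
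\bibitem[Gr]{Gr} H. Grauert, \"Uber Modifikationen und exzeptionelle analytische Mengen, Math. Ann. 146 (1962).
\bibitem[HKY]{HKY} A. Hoshi, H. Kitayama and A. Yamasaki, Rationality problem of three-dimensional monomial group actions, J. Algebra 341 (2011).
\bibitem[JL]{JL} Z. Jiang and Y. Luo, Varieties admitting polarized Galois endomorphisms, arXiv:2610.05248.
\bibitem[JLR]{JLR} E. Jovinelly, B. Lehmann and E. Riedl, Free curves and fundamental groups, arXiv:2510.27031.
\bibitem[KT]{KT} T. Kawakami and B. Totaro, Endomorphisms of varieties and Bott vanishing, arXiv:2302.11921.
\bibitem[Ko]{Ko} J. Koll\'ar, Rational curves on algebraic varieties, Springer, 1996.
\bibitem[KM]{KM} J. Koll\'ar and S. Mori, Birational geometry of algebraic varieties, Cambridge Univ. Press, 1998.
\bibitem[KX]{KX} J. Koll\'ar and C. Xu, Fano varieties with large degree endomorphisms, arXiv:0901.1692.
\bibitem[LZ]{LZ} C. Li and Z. Zhou, Minimal log discrepancy and orbifold curves, arXiv:2502.11847.
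\bibitem[MaZ]{MaZ} S. Matsumura and G. Zhong, Positivity of compact K\"ahler varieties admitting an int-amplified endomorphism, arXiv:2609.09869.
\bibitem[MZ]{MZ} S. Meng and D.-Q. Zhang, Structures theorems and applications of non-isomorphic surjective endomorphisms of smooth projective threefolds, arXiv:2309.07005.
\bibitem[MZZ]{MZZ} S. Meng, D.-Q. Zhang and G. Zhong, Non-isomorphic endomorphisms of Fano threefolds, arXiv:2008.10295.
\bibitem[MYY]{MYY} J. Moraga, J. I. Y\'a\~nez and W. Yeong, Polarized endomorphisms of Fano varieties with complements, arXiv:2401.15506.
\bibitem[Mo1]{Mo1} S. Mori, On 3-dimensional terminal singularities, Nagoya Math. J. 98 (1985).
\bibitem[Mo2]{Mo2} S. Mori, Flip theorem and the existence of minimal models for 3-folds, J. Amer. Math. Soc. 1 (1988).
\bibitem[Pr]{Pr} Yu. Prokhorov, Fields of invariants of finite linear groups, Progr. Math. 282, Birkh\"auser, 2010.
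\bibitem[Sa]{Sa} V. G. Sarkisov, On conic bundle structures, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).
\bibitem[Vo]{Vo} V. E. Voskresenskii, Algebraic groups and their birational invariants, Amer. Math. Soc., 1998.
\bibitem[Yo]{Yo} S. Yoshikawa, Construction of log Calabi--Yau boundaries from int-amplified endomorphisms, arXiv:2610.09437.
\bibitem[Z1]{Z1} D.-Q. Zhang, Polarized endomorphisms of uniruled varieties, with an appendix by Y. Fujimoto and N. Nakayama, arXiv:0903.1256.
\bibitem[Z2]{Z2} D.-Q. Zhang, Rationality of rationally connected threefolds admitting non-isomorphic endomorphisms, arXiv:1011.1705.
\end{thebibliography}
\end{document}
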